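\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\Gb}{\overline{G}}
\newcommand{\Go}{\overline{G}_0}
\newcommand{\Hb}{\overline{H}}
\newcommand{\Zb}{\overline{Z}}
\newcommand{\Mp}{\overline{Sp}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\bs}{\backslash}
\newcommand{\mm}{\mathsf m}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Multiplicities and Whittaker functionals in the genuine cuspidal spectrum of the metaplectic double cover of $GSp_{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a number field and let $\Gb$ be the metaplectic double cover of $GSp_{2n}(\A_F)$. We decompose the genuine cuspidal spectrum of $\Gb$. On its part with generic Arthur parameters, multiplicity one holds if $n$ is odd. If $n$ is even we prove a multiplicity formula, which is exact for parameters without quadratic self-twists, and we deduce that the multiplicities are unbounded. We determine the cuspidal representations whose local Whittaker models are unique, extending to every rank a theorem of Gelbart and Piatetski-Shapiro. For generic parameters local uniqueness fails, but we prove that the global Whittaker functional satisfies a product formula under endoscopy. In particular, the product $c_1(d)\cdots c_n(d)$ of the Fourier coefficients of $n$ cuspidal eigenforms of half-integral weight, with distinct cuspidal Shimura lifts, is the $d$-th Whittaker coefficient of a single cusp form of rank $n$, signs included.
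\end{abstract}

\section{Introduction}

The subject of this paper is the space of genuine cusp forms on the double cover of $GSp_{2n}$. For $n=1$ it was studied by Gelbart and Piatetski-Shapiro, \cite{GP80}, \cite{GP83}, and by Flicker, \cite{Fl}. In higher rank the local theory was begun by Szpruch, \cite{Sz13}. He reduced it to the theory of the double cover of $Sp_{2n}$ when $n$ is odd, and showed by examples that the reduction breaks down when $n$ is even. We treat the global theory for both parities. We first fix some notation.

Let $F$ be a number field, $\A$ its ring of adeles and $\psi$ a non-trivial character of $F\bs\A$. Put $G=GSp_{2n}$ and $G_0=Sp_{2n}$. Let $Z$ be the center of $G$ and $\lambda$ the similitude character. We write $\Gb$, $\Go$, $\Zb$ for the metaplectic double covers of the groups of adelic points, and we put $\Hb=\Zb\,\Go$. Let $\Gamma=F^*/F^{*2}$, and let $\chi_a$ be the quadratic character attached to $a$. All representations of covering groups are genuine, and $m(\pi)$ is the multiplicity of $\pi$ in the cuspidal spectrum.

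By Gan and Ichino, \cite{GI}, the discrete spectrum of $\Go$ is a sum of spaces $L^2_\phi$ indexed by parameters $\phi=\boxplus_i\phi_i\boxtimes S_{d_i}$. The parameter is called generic if all the $d_i$ are $1$. In that case $L^2_\phi$ is described by local packets $\{\sigma(\phi_v,\eta_v)\}$, a finite group $\mathcal S_\phi$ and a character $\epsilon_\phi$ of it; see Section \ref{known}. The group $\Gamma$ acts on parameters by twisting. We shall see that the cuspidal spectrum of $\Gb$ is a sum of spaces $L^2_{[\phi]}$ indexed by the orbits. For odd $n$ the local reduction of \cite{Sz13} has an exact global analog.

\medskip\noindent
{\bf Theorem A.} {\it Let $n$ be odd and let $\omega$ be a genuine unitary character of $Z(F)\bs\Zb$. The map
$$\sigma\mapsto \Ind_{\Hb}^{\Gb}(\omega\boxtimes\sigma)$$
is a bijection between the irreducible cuspidal representations of $\Go$ and those of $\Gb$, both taken with central character agreeing with $\omega$. It preserves multiplicities. In particular, a cuspidal representation of $\Gb$ with a generic parameter has multiplicity one.}
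\medskip

Let $n$ be even and let $\phi$ be generic. Denote by $\Gamma_\phi$ the stabilizer of $\phi$ in $\Gamma$, a finite group. Let $\pi=\otimes\pi_v$ be an irreducible unitary representation of $\Gb$ with automorphic central character, and let $m_\phi(\pi)$ be its multiplicity in $L^2_{[\phi]}$. For $s\in\mathcal S_\phi$ put
$$\la s,\pi_v\ra=\sum_{\eta_v}\eta_v(s)\,\dim\Hom_{\Gb_{0,v}}\bigl(\sigma(\phi_v,\eta_v),\pi_v\bigr).$$

\noindent
{\bf Theorem B.} {\it Let $n$ be even.\\
1. Let $\xi$ run over a set of characters of $\A^*/\A^{*2}$ whose restrictions are the distinct characters of $\Gamma_\phi$. Then
$$\sum_\xi m_\phi\bigl(\pi\otimes(\xi\circ\lambda)\bigr)=\frac1{|\mathcal S_\phi|}\sum_{s\in\mathcal S_\phi}\epsilon_\phi(s)\prod_v\la s,\pi_v\ra .$$
If $\phi$ has no quadratic self-twist, the left hand side is $m_\phi(\pi)$.\\
2. For every $F$ and every even $n\geq2$, the multiplicities $m(\pi)$ of the cuspidal representations of $\Gb$ with generic parameters are unbounded.}
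\medskip

The method, Mackey theory between a group and its derived group, goes back to Labesse and Langlands, \cite{LL}, and for $n=1$ to \cite{GP83}. Unbounded multiplicities were found for $G_2$ in \cite{GGJ}. Here they occur although the generic spectrum of the derived group is multiplicity free. The reason is that one $\pi_v$ may contain several members of the same packet.

We turn to Whittaker functionals. Following \cite{GP80}, call $\pi_v$ distinguished if its space $\Wh(\pi_v)$ of Whittaker functionals is one dimensional.

\medskip\noindent
{\bf Theorem C.} {\it Let $n\geq1$ and let $\pi$ be an irreducible subrepresentation of $L^2_{[\phi]}$. The following hold for almost all $v$.\\
1. If $\phi$ is generic then $\dim\Wh(\pi_v)=4$, unless $n$ is even and $\phi_v$ is fixed by the unramified quadratic twist. In that case the dimension is $2$.\\
2. If $\phi=\phi'\boxplus(\chi_c\boxtimes S_2)$, with $c\in F^*$ and $\phi'$ generic or empty, then $\pi_v$ is distinguished.\\
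3. In all other cases $\Wh(\pi_v)=0$.}
\medskip

For $n=1$ the second case consists of the theta series, and one recovers the classification in \cite{GP80}.

In the first case local uniqueness gives no Euler product for the global Whittaker functional. Under translation by rational similitudes this functional yields the Whittaker coefficients $W_d$, $d\in F^*$, of a representation $\sigma$ of $\Go$. Let $\mathcal D$ be the set of $d$ which are squarefree outside a finite set of places $S$ and lie in a fixed class modulo fourth powers at $S$. For $d\in\mathcal D$ the coefficients $W_d$ define numbers $c_\sigma(d)$, well defined up to a common factor; see \eqref{cdef}. For $n=1$ these are the normalized Fourier coefficients of a form of half-integral weight. Our main result on Whittaker functionals computes them in higher rank.

\medskip\noindent
{\bf Theorem D.} {\it Let $\sigma'$ be an irreducible cuspidal representation of $\Mp_{2m}(\A)$ with a generic parameter $\phi'$. Let $\sigma''$ be an irreducible cuspidal representation of $\overline{SL}_2(\A)$ whose parameter is a cuspidal representation $\tau$ of $PGL_2(\A)$ not occurring in $\phi'$. Assume that $\phi'$ and $\tau$ are unramified outside $S$ and that $c_{\sigma'}c_{\sigma''}$ is not identically zero on $\mathcal D$. Then there are an irreducible cuspidal representation $\sigma$ of $\Mp_{2m+2}(\A)$ with parameter $\phi'\boxplus\tau$ and a constant $\kappa\neq0$ such that
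$$c_\sigma(d)=\kappa\,c_{\sigma'}(d)\,c_{\sigma''}(d)\qquad\text{for all }d\in\mathcal D .$$
Consequently, if $\sigma_1,\dots,\sigma_n$ are cuspidal representations of $\overline{SL}_2(\A)$ with distinct cuspidal parameters unramified outside $S$, then $c_{\sigma_1}\cdots c_{\sigma_n}$ is a multiple of $c_\sigma$ for a cuspidal representation $\sigma$ of $\Mp_{2n}(\A)$.}
\medskip

The formula of Lapid and Mao, proved in \cite{LM} under archimedean hypotheses, relates $|c_\sigma(d)|^2$ to $L(\frac12,\phi\otimes\chi_d)$. It therefore accounts for the absolute values in Theorem D, but it says nothing about the arguments. Theorem D states that the square roots of central values selected by metaplectic forms of different ranks are compatible, for all $d$ at once.

The proof restricts a residual representation of $\Mp_{4m+2}(\A)$ to $\Mp_{2m+2}\times\Mp_{2m}$. Lifts of this shape were introduced for holomorphic forms by Ikeda, \cite{Ik}; see also \cite{At}. The residual kernels appear in \cite{GRS}, and Ginzburg, \cite{Gi}, used such kernels to construct generic endoscopic lifts. Our computation is modelled on those made for the Weil representation in \cite{Fu} and \cite{MR}. The point we add is its uniformity in $d$. The coefficient $W_d$ of the kernel is a Poincar\'e series on the smaller group, and its components outside $S$ are the unit ones, even at the primes dividing $d$.

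The results have the following limits.

1. If $\Gamma_\phi\neq1$, Theorem B gives the sum of $|\Gamma_\phi|$ multiplicities. The individual terms are given by \eqref{inv}, but we do not express them through local data.

2. We expect the formula of Theorem D for any two disjoint generic parameters. It is proved here only when one of them is two dimensional.

3. We use the theorems of \cite{GI} and \cite{GS}, which rest on the endoscopic classification of \cite{Ar} and \cite{Is}. The bijection in Theorem A and Proposition \ref{poincare} do not depend on that classification.

Section \ref{prelim} collects notation and known results. In Section \ref{structure} we write the cuspidal spectrum of $\Gb$ as an induced representation. Theorems A and B are proved in Section \ref{mult}, and Theorems C and D in Section \ref{whi}.

\section{Preliminaries}\label{prelim}

\subsection{General notation}

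We write $h^g=g^{-1}hg$ and $\sigma^g(h)=\sigma(h^g)$. For an $F$-group $R$ put $[R]=R(F)\bs R(\A)$. If $R$ is unipotent, $[R]$ has volume $1$ and $R(\A)$ is identified with its canonical lift to the cover. Parabolic induction is normalized. Genuine representations of the $GL$ factors of a Levi subgroup are identified with linear ones by means of the Weil factor $\gamma_\psi\circ\det$.

The letter $S$ denotes a finite set of places containing the archimedean places, the dyadic places and those where $\psi$ is ramified. Functionals are always continuous functionals on smooth vectors.

\subsection{The groups}

Let $x_1,\dots,x_n,x_1^*,\dots,x_n^*$ be a symplectic basis, with $\la x_i,x_i^*\ra=1$. Put $i(a)=\mathrm{diag}(I_n,aI_n)$. Conjugation by $i(a)$ lifts uniquely to the cover, and $\Gb_v=F_v^*\ltimes\Gb_{0,v}$, $\Gb=\A^*\ltimes\Go$. Thus $G(F)=F^*\ltimes G_0(F)$ is a subgroup of $\Gb$. For $v\notin S$ let $K_{0,v}$ be the unique lift of $G_0(O_v)$ and let $K_v=O_v^*\ltimes K_{0,v}$. Their products over $v\notin S$ are $K_0^S$ and $K^S$.

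We use Rao's coordinates and the Hilbert symbol $(\cdot,\cdot)_v$. For $p(A)=\mathrm{diag}(A,{}^tA^{-1})$, $z\in\Zb_v$ and $g\in\Gb_v$ we have
\begin{align}
(p(A),1)(p(A'),1)&=\bigl(p(AA'),(\det A,\det A')_v\bigr),\nonumber\\
(p(A),1)^{i(a)}&=\bigl(p(A),(\det A,a)_v\bigr),\label{levi}\\
z^g&=(z,\lambda(g))_v^n\,z.\label{center}
\end{align}
See Sections 2 and 3 of \cite{Sz13}; these computations are valid at every place. Hence $\Zb$ is central in $\Hb$. The center of $\Gb$ is $\Zb$ for even $n$ and $\overline{Z(\A)^2}$ for odd $n$.

For $t\in F_S^{*2}$ put $\mm_n(t)=(p(tI_n),1)$. This element is central in the cover of the Siegel Levi subgroup and is fixed by $i(a)$. Under the block embedding, $\mm_a(t)\mm_b(t)=\mm_{a+b}(t)$.

\subsection{Known results for $\Go$}\label{known}

A parameter is a multiplicity free sum $\phi=\boxplus_i\phi_i\boxtimes S_{d_i}$ of total dimension $2n$. Here $\phi_i$ is a self-dual cuspidal representation of a general linear group, symplectic if $d_i$ is odd and orthogonal if $d_i$ is even. The local exponents of $\phi_i$ lie in $(-\frac12,\frac12)$.

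For generic $\phi$, let $\mathcal S_\phi$ be the $\mathbb Z/2$-vector space with a basis $s_i$ indexed by the summands, and put $\epsilon_\phi(s_i)=\epsilon(\frac12,\phi_i)$. The local group $\mathcal S_{\phi_v}$ has a basis indexed by the distinct irreducible symplectic summands of $\phi_v$, and it receives a natural map from $\mathcal S_\phi$. Its characters $\eta_v$ index the members $\sigma(\phi_v,\eta_v)$ of the local packet. If $v\notin S$ and $\phi_v$ is unramified, the packet consists of one spherical representation. We use the following theorems.

\medskip\noindent
(I) \cite[Theorem 1.1]{GI}. The genuine discrete spectrum of $\Go$ is $\bigoplus_\phi L^2_\phi$, where $L^2_\phi$ is the full near equivalence class with the Satake parameters of $\phi$.

\medskip\noindent
(II) The multiplicity formula of \cite{GI}, whose hypothesis is supplied by \cite{Is}. If $\phi$ is generic then $L^2_\phi$ is the multiplicity free sum of the $\otimes_v\sigma(\phi_v,\eta_v)$ for which $\prod_v\eta_v=\epsilon_\phi$ on $\mathcal S_\phi$.

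\medskip\noindent
(III) \cite[Theorem 12.1]{GS}; see also \cite{Li}. For tempered $\phi_v$ we have $\sigma(\phi_v,\eta)^{i(a)}\simeq\sigma(\phi_v\chi_a,\eta')$, where for each symplectic summand $\rho$
$$\eta'(\rho\chi_a)=\eta(\rho)\,\epsilon(\tfrac12,\rho)\,\epsilon(\tfrac12,\rho\chi_a)\,\chi_a(-1)^{\frac12\dim\rho}.$$

\subsection{Whittaker coefficients}

Let $N$ be the maximal unipotent subgroup of $G_0$ fixing the flag defined by $x_1,\dots,x_n$. For $u\in N$ and $i<n$ let $u_i$ be the coefficient of $x_i$ in $ux_{i+1}$. Let $u_n$ be the coefficient of $x_n$ in $ux_n^*$. Put
$$\psi_d(u)=\psi(u_1+\dots+u_{n-1}+du_n),\qquad W_d(\varphi)(g)=\int_{[N]}\varphi(ug)\psi_d(u)^{-1}du .$$
The characters $\psi_d$, $d\in F^*$, are permuted transitively by $i(F^*)$. Fix $\delta\in F_S^*$ and let
$$\mathcal D=\{d\in F^*\mid d\in\delta F_S^{*4},\ v(d)\in\{0,1\}\text{ for all }v\notin S\}.$$
For each $d\in\mathcal D$ choose $t_d\in F_S^{*2}$ with $d=\delta t_d^2$.

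Let $\sigma$ be irreducible, cuspidal and unramified outside $S$. On its $K_0^S$-fixed vectors, $\varphi\mapsto W_d(\varphi)(\mm_n(t_d)^{-1})$ is a $\psi_\delta$-Whittaker functional for $N(F_S)$. Such a functional is unique up to a scalar, by \cite{Sz07} and \cite[Chapter 15]{Wa}. Fix a non-zero one, $\ell_\sigma$, and define $c_\sigma(d)$ by
\begin{equation}\label{cdef}
W_d(\varphi)\bigl(\mm_n(t_d)^{-1}\bigr)=|t_d|_S^{-n(n+1)/2}\,c_\sigma(d)\,\ell_\sigma(\varphi).
\end{equation}
If there is no such functional, put $c_\sigma=0$.

\section{Some structural facts about the cuspidal spectrum}\label{structure}

For an irreducible representation $\sigma_v$ of $\Gb_{0,v}$ let $X(\sigma_v)\subset F_v^*/F_v^{*2}$ be the group of $a$ with $\sigma_v^{i(a)}\simeq\sigma_v$.

\begin{lem}\label{unram}
Let $v\notin S$ and let $\sigma_v$ be spherical. If $a$ is a unit, then $\sigma_v^{i(a)}$ is spherical and its Satake parameter is that of $\sigma_v$ twisted by $\chi_a$. If $v(a)$ is odd, $\sigma_v^{i(a)}$ is not spherical. In particular $X(\sigma_v)\subset O_v^*/O_v^{*2}$, and $\sigma_v$ occurs at most once in an irreducible representation of $\Gb_v$ when $n$ is even.
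\end{lem}
\begin{proof}
By \eqref{levi}, conjugation by $i(a)$ twists each character in the cuspidal support by $\chi_a$. Units normalize $K_{0,v}$, and $\chi_a$ is ramified when $v(a)$ is odd. The last assertion follows from Clifford theory, since $X(\sigma_v)$ is cyclic.
\end{proof}

The map $\lambda$ identifies $\Gb/\Hb$ with $\A^*/\A^{*2}$, in which $\Gamma$ is discrete and cocompact. We have $G(F)\cap\Hb=Z(F)G_0(F)$. Fix a unitary automorphic character $\chi$ of the center of $\Gb$. Sending a function $\varphi$ to $g\mapsto(h\mapsto\varphi(hg))$ gives an isomorphism
\begin{equation}\label{induced}
L^2_{\rm cusp}(\Gb,\chi)\simeq\Ind_{G(F)\Hb}^{\Gb}L^2_{\rm cusp}(\Hb,\chi),
\end{equation}
where $\gamma\in G(F)$ acts on functions on $\Hb$ by $(\gamma\varphi)(h)=\varphi(h^\gamma)$. Cuspidality is preserved because $G$ and $G_0$ have the same unipotent subgroups.

The space $L^2_{\rm cusp}(\Hb,\chi)$ is the sum of its eigenspaces $L(\omega)$, where $\omega$ runs over the characters of $Z(F)\bs\Zb$ extending $\chi$. Restriction identifies $L(\omega)$ with the part of $L^2_{\rm cusp}(\Go)$ whose central character agrees with $\omega$. By Lemma \ref{unram}, $\gamma$ carries the part with parameter $\phi$ to the part with parameter $\phi\otimes\chi_{\lambda(\gamma)}$. Hence \eqref{induced} is a direct sum over the $\Gamma$-orbits of parameters. Its summands are the spaces $L^2_{[\phi]}$.

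Assume for the next lemma that $n$ is even, so that $\omega=\chi$. Let $\sigma$ be an irreducible summand of $L(\omega)$. Denote by $V_\sigma$ its isotypic space and by $G(F)_\sigma$ its stabilizer. Let $\pi$ be an irreducible unitary representation of $\Gb$ with central character $\omega$. If every $\pi_v$ contains $\sigma_v$, let $\pi[\sigma]=\otimes_v\pi_v[\sigma_v]$ be the tensor product of the isotypic spaces. It is formed with respect to the normalized projections of the $K_v$-fixed vectors, which are non-zero for almost all $v$ by Lemma \ref{unram}. Otherwise put $\pi[\sigma]=0$.

\begin{lem}\label{mackey}
The representation $\Ind_{G(F)_\sigma\Hb}^{\Gb}V_\sigma$ is a Hilbert sum of irreducible representations. The multiplicity of $\pi$ in it is $\dim\Hom_{G(F)_\sigma\Hb}(\pi[\sigma],V_\sigma)$.
\end{lem}
\begin{proof}
Let $E_v\subset\Gb_v$ be the stabilizer of $\sigma_v$ and let $E\subset\Gb$ be the restricted product of these groups. By Lemma \ref{unram}, $(K^S\cap E)\Hb$ has finite index in $E$ for large $S$. Put $I=\Ind_{G(F)_\sigma\Hb}^EV_\sigma$. A vector of $I$ fixed by $K^S\cap E$ is determined by its values at finitely many points. These vectors therefore generate a subrepresentation whose restriction to $\Go$ is a finite multiple of $\sigma$. As $S$ grows these subrepresentations exhaust $I$.

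It follows that $I$ is a Hilbert sum of representations $\tilde\sigma=\otimes\tilde\sigma_v$. Here $\tilde\sigma_v$ is an irreducible representation of $E_v$ lying over $\omega_v\boxtimes\sigma_v$, and it has a vector fixed by $K_v\cap E_v$ for almost all $v$. Frobenius reciprocity holds as for a subgroup of finite index. So the multiplicity of $\tilde\sigma$ is $\dim\Hom_{G(F)_\sigma\Hb}(\tilde\sigma,V_\sigma)$. Finally,
$$\Ind_E^{\Gb}\tilde\sigma=\bigotimes_v\Ind_{E_v}^{\Gb_v}\tilde\sigma_v .$$
By Clifford theory, local induction is a bijection onto the irreducible representations lying over $\omega_v\boxtimes\sigma_v$, with inverse $\pi_v\mapsto\pi_v[\sigma_v]$.
\end{proof}

We also need a criterion for cuspidality. It does not assume finiteness under the center of the enveloping algebra. Here $n$ is arbitrary.

\begin{lem}\label{cuspidal}
Let $\phi$ be generic and unramified outside $S$. Let $\Phi$ be a smooth genuine function of uniform moderate growth on $G_0(F)\bs\Go$, fixed by $K_0^S$. Assume that, for each $v\notin S$, $\Phi$ is killed by a power of the maximal ideal attached to $\phi_v$ in the spherical Hecke algebra. Then $\Phi$ is cuspidal and lies in $L^2_\phi$. In particular $L^2_\phi$ is cuspidal.
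\end{lem}
\begin{proof}
Suppose $\Phi$ is not cuspidal. Let $P=MU$ be minimal among the standard parabolic subgroups with $\Phi_P\neq0$. After a right translation at $S$, the restriction of $\delta_P^{-1/2}\Phi_P$ to $\overline{M(\A)}$ is non-zero and cuspidal. Write $\overline{M(\A)}=\overline{M}^1\times A_M$, where $A_M\simeq\mathbb R^j$ and $j\geq1$. There are an irreducible cuspidal representation $\rho$ of $\overline M^1$ and a form $f\in\rho$, spherical outside $S$, such that
$$b(a)=\int_{M(F)\bs M^1}\delta_P^{-1/2}(a)\,\Phi_P(ya)\overline{f(y)}\,dy$$
is a non-zero continuous function on $A_M$.

For $v\notin S$ the spherical Hecke algebra of $\overline M_v$ acts on such functions by difference operators. These include the translations by a fixed multiple of $\log q_v$ in each coordinate. That algebra is finite over the Hecke algebra of $\Gb_{0,v}$, so each of these translations satisfies a polynomial equation on $b$. Take two places of different residual characteristics. Then the translates of $b$ by a dense subgroup of $A_M$ span a finite dimensional space. This space is stable under all translations, so it contains a character of $A_M$.

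Hence a twist $\rho_1\otimes\dots\otimes\rho_j\otimes\rho_0$ of $\rho$ has the Satake parameters of $\phi$ outside $S$. Apply (I) to the metaplectic factor $\rho_0$, and then the classification theorem of \cite{JS}. We find that $\phi$ contains $\rho_1\boxplus\rho_1^\vee$. This is impossible, since the summands of $\phi$ are self-dual and distinct.

So $\Phi$ is cuspidal, and therefore square integrable. The Hecke algebras act semisimply on the cuspidal spectrum, so $\Phi\in L^2_\phi$ by (I).
\end{proof}

\section{Multiplicity theorems}\label{mult}

\subsection{The odd case}

\begin{proof}[Proof of Theorem A]
Let $\chi$ be the restriction of $\omega$ to the center. Its automorphic extensions to $\Zb$ are the characters $\omega\chi_a$, $a\in\Gamma$. By \eqref{center}, $\Gamma$ permutes the spaces $L(\omega\chi_a)$ simply transitively. Thus $L^2_{\rm cusp}(\Hb,\chi)=\Ind_{\Hb}^{G(F)\Hb}L(\omega)$, and \eqref{induced} becomes
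$$L^2_{\rm cusp}(\Gb,\chi)\simeq\Ind_{\Hb}^{\Gb}L(\omega)=\bigoplus_\sigma m(\sigma)\bigotimes_v\Ind_{\Hb_v}^{\Gb_v}(\omega_v\boxtimes\sigma_v).$$
By \eqref{center} again, $\Gb_v/\Hb_v$ acts freely on the genuine characters of $\Zb_v$. So each local factor is irreducible, as in \cite{Sz13}, and $\sigma_v$ is recovered from it as the $\omega_v$-eigenspace. The last assertion follows from (II).
\end{proof}

\subsection{The even case}

\begin{proof}[Proof of part 1 of Theorem B]
A self-twist of $\phi$ is unramified wherever $\phi$ is, so $\Gamma_\phi$ is finite. Let $\omega$ be the central character of $\pi$ and put
$$\mathcal M=\bigoplus_\sigma\Hom_{\Hb}(\pi[\sigma],V_\sigma),$$
where $\sigma$ runs over the finitely many irreducible summands of $L^2_\phi\cap L(\omega)$. They are cuspidal by Lemma \ref{cuspidal}.

Let $\gamma\in G(F)$ with $\lambda(\gamma)\in\Gamma_\phi$. It maps $V_\sigma$ to $V_{\sigma^\gamma}$. It also maps $\pi[\sigma]$ to $\pi[\sigma^\gamma]$, since it lies in $K_v$ for almost all $v$. This defines an action of $\Gamma_\phi$ on $\mathcal M$. Summing Lemma \ref{mackey} over the $\Gamma_\phi$-orbits of the $\sigma$ gives
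\begin{equation}\label{inv}
m_\phi(\pi)=\dim\mathcal M^{\Gamma_\phi}.
\end{equation}
Replacing $\pi$ by $\pi\otimes(\xi\circ\lambda)$ twists this action by $\xi|_{\Gamma_\phi}$. So the left hand side in the theorem is $\dim\mathcal M$. By (II),
\begin{equation}\label{dimM}
\dim\mathcal M=\sum_{\prod\eta_v=\epsilon_\phi}\ \prod_v\dim\Hom_{\Gb_{0,v}}\bigl(\sigma(\phi_v,\eta_v),\pi_v\bigr).
\end{equation}
The condition on central characters is automatic for a non-zero term. Almost all the factors in such a term are $1$, by Lemma \ref{unram}. It remains to detect the condition $\prod\eta_v=\epsilon_\phi$ by orthogonality on $\mathcal S_\phi$.
\end{proof}

\begin{proof}[Proof of part 2 of Theorem B]
Let $T$ be a non-empty finite set of finite places, and let $v_1,\dots,v_n$ be distinct finite places outside $T$. For $v\in T$ let $\chi_{e_v}$ be the unramified character of order $2$. Write $St$ for the Steinberg representation. Square integrable components of a cusp form may be prescribed at finitely many places, \cite{Cl}. So there are cuspidal representations $\tau_1,\dots,\tau_n$ of $PGL_2(\A)$ such that:

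(a) for $v\in T$, $\tau_{i,v}=St$ if $i\leq n/2$ and $\tau_{i,v}=St\otimes\chi_{e_v}$ if $i>n/2$;

(b) $\tau_{i,v_i}=St$, and $\tau_{j,v_i}$ is supercuspidal for $j\neq i$.

Put $\phi=\tau_1\boxplus\dots\boxplus\tau_n$. By (b), the $\tau_i$ are distinct and a self-twist of $\phi$ fixes each of them. A dihedral representation has no Steinberg component. Thus $\Gamma_\phi=1$.

Let $\eta_{v_i}$ take the value $\epsilon(\frac12,\tau_i)$ on the Steinberg summand and $1$ on the others. Let all the other $\eta_v$ be trivial. Then $\prod\eta_v=\epsilon_\phi$, so $\sigma=\otimes\sigma(\phi_v,\eta_v)$ is cuspidal. Extend its central character to a unitary character $\omega$ of $Z(F)\bs\Zb$. Choose irreducible representations $\pi_v$ lying over $\omega_v\boxtimes\sigma_v$, almost all of them $K_v$-spherical, and put $\pi=\otimes\pi_v$.

For $v\in T$ we have $\mathcal S_{\phi_v}=(\mathbb Z/2)^2$. Also $\epsilon(\frac12,St)=-1$, $\epsilon(\frac12,St\otimes\chi_{e_v})=1$ and $\chi_{e_v}(-1)=1$. By (III), $\sigma_v^{i(e_v)}$ is the member of the same packet with character $(-1,-1)$. It also occurs in $\pi_v$.

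Replace $\eta_v$ by $(-1,-1)$ at the places of a subset $T'\subset T$. This multiplies each $\prod_v\eta_v(s_i)$ by $(-1)^{|T'|}$. Every subset of even order thus gives a non-zero term in \eqref{dimM}. Therefore
$$m(\pi)\geq m_\phi(\pi)\geq2^{|T|-1}.\qedhere$$
\end{proof}

\section{Whittaker functionals}\label{whi}

\subsection{Distinguished representations}

\begin{proof}[Proof of Theorem C]
For almost all $v$, $\pi_v$ lies over $\omega_v\boxtimes\sigma_v$, where $\sigma_v$ is spherical with the Satake parameter of $\phi$. Let $Y\subset F_v^*/F_v^{*2}$ be the stabilizer of $\omega_v\boxtimes\sigma_v$. By \eqref{center} and Lemma \ref{unram}, $|Y|=2$ if $n$ is even and the Satake parameter is fixed by the unramified quadratic twist. Otherwise $|Y|=1$. The restriction of $\pi_v$ to $\Hb_v$ is multiplicity free, so
$$\dim\Wh(\pi_v)=\frac{k}{|Y|},\qquad k=\sum_{a\in F_v^*/F_v^{*2}}\dim\Hom_{N(F_v)}(\sigma_v,\psi_a).$$
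We must show that $k$ is $4$, $1$ and $0$ in the three cases. We use exactness of twisted Jacquet functors and Rodier's heredity; see \cite{Ba} and Section 6 of \cite{Sz13}.

Write $\sigma_v$ as a constituent of the principal series $I$ induced from unramified characters $\mu_1,\dots,\mu_n$ with exponents $e_1\geq\dots\geq e_n\geq0$. Unitary principal series of $\Mp$ are irreducible, \cite[Theorem 5.1]{Sz12}. So $I$ is a standard module, and $\sigma_v$ is the image of its standard intertwining operator. That operator is a product of operators of rank one. Those for $GL_2$ are bijective if $e_i\pm e_j<1$, and those for $\overline{SL}_2$ are bijective if $e_i<\frac12$.

In the first case all $e_i<\frac12$. Hence $\sigma_v=I$ and $k=4$.

In the second case $\mu_1=\chi_c|\cdot|^{1/2}$ and the other exponents are less than $\frac12$. Only one operator of rank one is not bijective, and its image is induced from an even Weil representation of $\overline{SL}_2$. The latter is generic for exactly one square class. So $k=1$.

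In the third case there are two possibilities. The first is that, after applying the Weyl group, $\mu_1=\mu_2|\cdot|$. Then $\sigma_v$ is a constituent of a representation induced from a character of a $GL_2$ block, and $k=0$. This happens if some $d_i\geq3$. It also happens if the sum of the $\phi_{i,v}$ with $d_i=2$ contains $\mu\oplus\mu^{-1}$ for some $\mu$. Otherwise that sum, being self-dual of dimension at least $2$, is the sum of the two unramified characters of order at most $2$. Then $\sigma_v$ is a constituent of two representations induced from Weil representations attached to different square classes. Again $k=0$.
\end{proof}

\subsection{A residual kernel}

From now on we use the notation of Theorem D. Let $W$ have the symplectic basis $x_i,x_i^*$, $i\leq m+1$, and let $W'$ have the symplectic basis $w_i,w_i^*$, $i\leq m$. Put $G'=Sp(W')$ and $V=W\oplus W'$. The groups $N\subset Sp(W)$ and $N'\subset G'$ are defined as in Section \ref{prelim}. The images of $\Mp(W)$ and $\Mp(W')$ in $\Mp(V)$ commute.

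Put $y_i=x_{i+1}+w_i$. The vectors
\begin{equation}\label{flag}
x_1,\ y_1,\ x_2,\ y_2,\ \dots,\ x_m,\ y_m,\ x_{m+1}
\end{equation}
form a basis of the Lagrangian spanned by the $x_i$ and the $w_i$. We use it, with its dual basis, as the standard basis of $V$. The last dual vector is $z^*=x_{m+1}^*-w_m^*$. Let $U$ be the corresponding maximal unipotent subgroup of $Sp(V)$. Let $Q$ be the standard parabolic subgroup with Levi part $L=GL_2^m\times SL_2$.

\begin{lem}\label{kernel}
There is an irreducible square integrable automorphic representation $\Theta$ of $\Mp(V)(\A)$, unramified outside $S$, whose constant term along $Q$ is non-zero and lies in
\begin{equation}\label{const}
\Ind_{\overline Q}\bigl(\tau|\cdot|^{-m}\otimes\dots\otimes\tau|\cdot|^{-1}\otimes\sigma''\bigr).
\end{equation}
Let $v\notin S$ and let $\tau_v$ be induced from $\mu_v\otimes\mu_v^{-1}$. Then $\Theta_v$ is a constituent of the representation $I(\mu_v)$ induced from the character $\mu_v\circ\det$ of the Siegel parabolic subgroup.
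\end{lem}
\begin{proof}
This construction is standard; compare \cite{GRS}. Consider the Eisenstein series induced from $\tau|\cdot|^{s_1}\otimes\dots\otimes\tau|\cdot|^{s_m}\otimes\sigma''$ near $s^0=(m,\dots,1)$, with sections unramified outside $S$. Outside $S$, the intertwining operators of rank one act by
$$\frac{L^S(z,\tau\times\tau)}{L^S(z+1,\tau\times\tau)}\quad(z=s_i\pm s_j),$$
$$\frac{L^S(z,\tau\times\tau)\,L^S(2z,\tau,\mathrm{Sym}^2)}{L^S(z+1,\tau\times\tau)\,L^S(2z+1,\tau,\mathrm{Sym}^2)}\quad(z=s_i).$$
The local operators at $S$ converge for $\mathrm{Re}\,z\geq1$, since all the exponents are less than $\frac12$. So the only polar hyperplanes through $s^0$ are $s_i-s_{i+1}=1$ and $s_m=1$, and they are simple.

Take the residue along all of them. In the constant term only the long Weyl element survives, and its contribution is not identically zero. Its exponent is $-s^0$, so the residue is square integrable; see \cite[I.4.11 and IV.1]{MW}. Let $\Theta$ be an irreducible summand, unramified outside $S$, of the representation generated by these residues. The last assertion holds because $\Theta_v$ and the spherical constituent of $I(\mu_v)$ have the same Satake parameter.
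\end{proof}

Fix a place $v_0\notin S$. Let $V_1$ be a symplectic space. Call a smooth function $\theta$ on $Sp(V_1)(F)\bs\Mp(V_1)(\A)$ {\it small} if it has the following property. Let $R$ be a unipotent $F$-subgroup and $c:R\to\mathbb G_a$ a homomorphism such that $\int_{[R]}\theta(ug)\psi(-c(u))du$ is not identically zero. Then there is $X\in\mathfrak{sp}(V_1)(F_{v_0})$ with
\begin{equation}\label{small}
X^2=0,\qquad dc(Y)=\tfrac12\operatorname{tr}(XY)\quad\text{for all }Y\in\operatorname{Lie}R.
\end{equation}

\begin{lem}
Every smooth vector $\theta\in\Theta$ is small.
\end{lem}
\begin{proof}
If the coefficient is non-zero then, by exactness, $I(\mu_{v_0})$ has a non-zero $(R(F_{v_0}),\psi\circ c)$-equivariant functional. By \cite[6.9 and 6.15]{BZ}, there is a Siegel parabolic subgroup $P$ over $F_{v_0}$ such that $\psi\circ c$ is trivial on $R(F_{v_0})\cap P$. So $dc$ extends to a linear form vanishing on $\operatorname{Lie}P$. This form is represented by an element of the nilradical of $\operatorname{Lie}P$, and such an element has square zero.
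\end{proof}

For $p,q\in V_1$ let $p\cdot q\in\mathfrak{sp}(V_1)$ be the map $r\mapsto\la r,p\ra q+\la r,q\ra p$. Then $\frac12\operatorname{tr}(X\,p\cdot q)=\la Xp,q\ra$. For $x\neq0$ let $H_x=\exp(x\cdot x^\perp)$ be the Heisenberg group attached to $x$. For $y\in x^\perp$ define $c_y:H_x\to\mathbb G_a$ by $uy=y+c_y(u)x$, and put
$$\theta^{x,y}(g)=\int_{[H_x]}\theta(ug)\psi(-c_y(u))\,du.$$

\begin{lem}\label{chain}
Let $\theta$ be small, and let the rational vectors $x,y$ span an isotropic plane $\Pi$. Then $\theta^{x,y}$ is left invariant under $U_\Pi(\A)$, where $U_\Pi$ is the unipotent radical of the stabilizer of $\Pi$. Its right translates restrict to small functions on $\Mp(\Pi^\perp/\Pi)(\A)$.
\end{lem}
\begin{proof}
Suppose $X$ satisfies \eqref{small} for $(H_x,c_y)$. Then $Xx=y+ax$ for a scalar $a$. Since $X^2x=0$, the vector $Xy$ lies in $\Pi$. Hence $X$ pairs trivially with $y\cdot\Pi^\perp$.

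Let $H'_y$ be the Heisenberg group attached to $y$ in $Sp(x^\perp/x)$. Expand $\theta^{x,y}$ along its center and then along its abelian quotient. By the above, only the constant term survives at each step. As $H_xH'_y$ is generated by $U_\Pi$ and the root group $y\mapsto y+cx$ of $GL(\Pi)$, this proves the first assertion.

A Fourier coefficient of $\theta^{x,y}$ along $R\subset Sp(\Pi^\perp/\Pi)$ is an integral of coefficients of $\theta$ along $U_\Pi R$, with the character trivial on $U_\Pi$. An element $X$ which pairs trivially with $\operatorname{Lie}U_\Pi$ stabilizes $\Pi$. If $X^2=0$, it induces an element of square zero on $\Pi^\perp/\Pi$. The second assertion follows.
\end{proof}

\subsection{The Whittaker coefficients of the kernel}

For $u\in U$ let $b_i(u)$ be the coefficient of $x_i$ in $uy_i$, and let $b_{m+1}(u)$ be the coefficient of $x_{m+1}$ in $uz^*$. Both are taken in the basis defined by \eqref{flag}. For $d\in F^*$ put
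$$\Lambda_d(\theta)(g)=\int_{[U]}\theta(ug)\,\psi\bigl(b_1(u)+\dots+b_m(u)+d\,b_{m+1}(u)\bigr)^{-1}du .$$
This is a Whittaker coefficient on $L$ of the constant term along $Q$. We have $w_i=y_i-x_{i+1}$ and $z^*=x_{m+1}^*-w_m^*$. It follows that $N'\subset U$ and that
\begin{equation}\label{equiv}
\Lambda_d(\theta)(ug)=\psi(-u_1-\dots-u_{m-1}+du_m)\,\Lambda_d(\theta)(g),\qquad u\in N'(\A).
\end{equation}

\begin{lem}\label{support}
Let $\theta\in\Theta$. Modulo $N'$, the restriction of $\Lambda_d(\theta)$ to $\Mp(W')(\A)$ is compactly supported in the finite adelic variable and rapidly decreasing at the archimedean places. Suppose that $v\notin S$, that $\theta$ is spherical at $v$ and that $v(d)\in\{0,1\}$. Then $\Lambda_d(\theta)(h)=0$ unless $h_v$ lies over $N'(F_v)G'(O_v)$.
\end{lem}
\begin{proof}
By \eqref{equiv} and the Iwasawa decomposition, it suffices to consider torus elements $t$, with $tw_i=t_iw_i$. The function $\Lambda_d(\theta)$ transforms by non-trivial characters under the $m$ simple root groups of $N'$. It also transforms by $\psi(c)$ under $\exp(c\,x_1\cdot w_1^*)\in U$, which sends $y_1$ to $y_1+cx_1$. The torus acts on these $m+1$ groups by
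$$t_1/t_2,\ \dots,\ t_{m-1}/t_m,\quad t_m^2,\quad t_1^{-1}.$$
Move each root element to the right of $t$. At a finite place this shows that these characters are bounded on the support. At an archimedean place, differentiation and uniform moderate growth give rapid decay as any of them grows. Their maximum dominates a positive power of $\max_i|t_i|^{\pm1}$.

At a place $v$ as in the statement, the bounds are
$$1\leq|t_1|\leq\dots\leq|t_m|,\qquad|dt_m^2|\leq1.$$
Since $v(d)\leq1$, the last one gives $|t_m|\leq1$. So all the $t_i$ are units. This applies to almost all $v$, and both assertions follow.
\end{proof}

\begin{prop}\label{poincare}
For $\theta\in\Theta$, $d\in F^*$ and $g\in\Mp(V)(\A)$,
$$\int_{[N]}\theta(ug)\psi_d(u)^{-1}du=\sum_{\gamma\in N'(F)\bs G'(F)}\Lambda_d(\theta)(\gamma g).$$
\end{prop}
\begin{proof}
The series converges absolutely by Lemma \ref{support}. So it is enough to prove the identity as an iterated sum. We do this for all small $\theta$, by induction on $m$. For $m=0$ there is nothing to prove.

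Let $m\geq1$. Write $N=N_1\ltimes(H_{x_1}\cap Sp(W))$, where $N_1$ acts on the orthogonal complement $W_1$ of $x_1,x_1^*$ in $W$. On the second factor $\psi_d$ equals $\psi\circ c_{x_2}$. The quotient of $H_{x_1}$ by this factor is isomorphic to $W'$. Expanding along it, the left hand side becomes
$$\sum_{w\in W'(F)}\int_{[N_1]}\theta^{x_1,x_2+w}(ug)\psi_d(u)^{-1}du .$$

The term $w=0$ vanishes. Indeed, by Lemma \ref{chain}, $\theta^{x_1,x_2}$ is invariant under the normal subgroup $N_1\cap H_{x_2}$ of $N_1$, and $\psi_d$ is non-trivial on it.

The non-zero $w$ form one $G'(F)$-orbit. Let $J$ be the stabilizer of $w_1$. We obtain
\begin{equation}\label{step}
\sum_{\gamma\in J(F)\bs G'(F)}\int_{[N_1]}\theta^{x_1,y_1}(u\gamma g)\psi_d(u)^{-1}du .
\end{equation}
Let $\Pi$ be spanned by $x_1,y_1$, and let $W_1'$ be the orthogonal complement of $w_1,w_1^*$ in $W'$. Define $j$ on $W_1$ by $j(x_2^*)=x_2^*-w_1^*$, the other basis vectors being fixed. It is an isometry into $\Pi^\perp$, and
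$$\Pi^\perp/\Pi=j(W_1)\oplus W_1'.$$
The group $N_1$ fixes $\Pi$ and $W_1'$ pointwise and commutes with $j$. By Lemma \ref{chain}, the inner integral in \eqref{step} is therefore the left hand side of the proposition for $m-1$ and a small function on $\Mp(\Pi^\perp/\Pi)(\A)$.

Apply the induction hypothesis. It gives a sum over $(N'\cap Sp(W_1'))(F)\bs Sp(W_1')(F)$, which is $N'(F)\bs J(F)$. The flag it uses is $x_2,y_2,\dots,x_{m+1}$. Together with the integration defining $\theta^{x_1,y_1}$ this gives $\Lambda_d$.
\end{proof}

The dependence of $\Lambda_d$ on $d$ can be read off from \eqref{const}. Let $\Theta_S$ be the space of smooth vectors of $\Theta$ which are spherical outside $S$.

\begin{lem}\label{lambda}
There is a non-zero functional $\Lambda$ on $\Theta_S$ such that for all $d\in\mathcal D$
$$\Lambda_d(\theta)\bigl(\mm_{2m+1}(t_d)^{-1}\bigr)=|t_d|_S^{-(m+1)^2}\,c_{\sigma''}(d)\,\Lambda(\theta).$$
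\end{lem}
\begin{proof}
The element $\mm_{2m+1}(t)$ is central in the cover of the Siegel Levi subgroup, so it is unaffected by the change of basis \eqref{flag}. It is the product of the scalar $t$ in each $GL_2$ block and of $\mm_1(t)$. The inverse of the scalar part acts on the constant term through $\delta_Q^{1/2}$ and the exponents in \eqref{const}. These contribute
$$|t|_S^{1-(2m+1)(m+1)}\qquad\text{and}\qquad|t|_S^{m(m+1)}.$$
By \eqref{cdef}, the last block contributes $|t_d|_S^{-1}c_{\sigma''}(d)$. The product is the stated factor.

The functional $\Lambda$ is obtained by restricting the constant term to $\overline L$ and applying the Whittaker functionals of the copies of $\tau$ and $\ell_{\sigma''}$. The restriction map is non-zero and $\overline{L(F_S)}$-equivariant, so its image is dense. Hence $\Lambda\neq0$.
\end{proof}

\subsection{The lift}

Let $h\mapsto h^\iota$ be conjugation by $i(-1)$ on $\Mp(W')$. For $\theta\in\Theta_S$ and a smooth $\varphi\in\sigma'$ which is spherical outside $S$, define
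$$\Phi_{\theta,\varphi}(g)=\int_{[G']}\theta(gh)\,\varphi(h^\iota)\,dh,\qquad g\in\Mp(W)(\A).$$
The integrand is a product of two genuine functions, so it descends to $G'(\A)$. Since $\varphi$ is rapidly decreasing, $\Phi_{\theta,\varphi}$ is smooth and of uniform moderate growth. Put $\phi=\phi'\boxplus\tau$.

\begin{lem}\label{hecke}
The function $\Phi_{\theta,\varphi}$ is cuspidal and lies in $L^2_\phi$.
\end{lem}
\begin{proof}
Fix $v\notin S$ and put $\mu=\mu_v$. The orbits of $Sp(W)\times Sp(W')$ on the Lagrangians of $V$ are indexed by $0\leq r\leq m$. A Lagrangian in the $r$-th orbit meets $W$ in dimension $r+1$ and $W'$ in dimension $r$. As in \cite{KR} and \cite[Section 3]{At}, $I(\mu)$ thus has a filtration with quotients
$$\Ind_{\overline P_{r+1}\times\overline P'_r}\Bigl(\mu(\det)|\det|^{\frac r2}\boxtimes\mu(\det)|\det|^{\frac{r+1}2}\boxtimes C_c^\infty(\Mp_{2m-2r})\Bigr).$$
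Here $P_{r+1}\subset Sp(W)$ and $P_r'\subset G'$ stabilize isotropic subspaces of the indicated dimensions. The two copies of $\Mp_{2m-2r}$ act on genuine functions by left translation and by right translation twisted by $\iota$.

By \eqref{levi} and $\gamma_\psi^{-1}=\chi_{-1}\gamma_\psi$, the involution $\rho\mapsto(\rho^\iota)^\vee$ fixes every unramified cuspidal support. So the unramified components of the Bernstein centers of the two copies act in the same way.

Let $\zeta$ lie in the unramified component of the Bernstein center of $\Mp(W)$. Define $\zeta'$ for $\Mp(W')$ by $\zeta'(\mathfrak c)=\zeta(\mu,\mathfrak c)$, where $\mathfrak c$ is a cuspidal support. The two characters in the display have the cuspidal supports
$$(\mu,\mu|\cdot|,\dots,\mu|\cdot|^r)\qquad\text{and}\qquad(\mu|\cdot|,\dots,\mu|\cdot|^r).$$
Thus $\zeta-\zeta'$ kills each quotient, and $(\zeta-\zeta')^{m+1}$ kills $\Theta_v$.

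In the pairing of $\Theta_v$ with $(\sigma'_v)^\iota$, the element $\zeta'$ acts by the scalar $\zeta'(\phi'_v)=\zeta(\phi_v)$. Hence $(\zeta-\zeta(\phi_v))^{m+1}$ kills $\Phi_{\theta,\varphi}$. The Bernstein center maps onto the spherical Hecke algebra, so Lemma \ref{cuspidal} applies.
\end{proof}

\subsection{The product formula}

\begin{prop}\label{formula}
For all $d\in\mathcal D$,
$$W_d(\Phi_{\theta,\varphi})\bigl(\mm_{m+1}(t_d)^{-1}\bigr)=|t_d|_S^{-\frac{(m+1)(m+2)}2}\,c_{\sigma'}(d)\,c_{\sigma''}(d)\,\mathcal J(\theta,\varphi),$$
where, for a measure independent of $d$,
$$\mathcal J(\theta,\varphi)=\int_{N'(F_S)\bs G'(F_S)}\Lambda(h\theta)\,\ell_{\sigma'}(h^\iota\varphi)\,dh .$$
The form $\mathcal J$ is not identically zero.
\end{prop}
\begin{proof}
Insert Proposition \ref{poincare} and unfold. This is justified by Lemma \ref{support}. Conjugation by $i(-1)$ changes the sign of $u_m$ and fixes the other $u_i$. So \eqref{equiv} gives
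$$W_d(\Phi_{\theta,\varphi})(g)=\int_{N'(\A)\bs G'(\A)}\Lambda_d(\theta)(gh)\,W_d(\varphi)(h^\iota)\,dh .$$
Take $g=\mm_{m+1}(t_d)^{-1}$. By Lemma \ref{support}, the places outside $S$ contribute only the unit coset, including the places with $v(d)=1$. So the integral is over $N'(F_S)\bs G'(F_S)$.

Replace $h$ by $\mm_m(t_d)^{-1}h$. This introduces the factor $|t_d|_S^{m(m+1)}$. Now apply Lemma \ref{lambda} and \eqref{cdef}. The total exponent of $|t_d|_S$ is
$$m(m+1)-(m+1)^2-\tfrac12m(m+1)=-\tfrac12(m+1)(m+2).$$
This proves the formula.

It remains to prove that $\mathcal J\neq0$. All groups and spaces are now taken over $F_S$. For $0\leq j\leq m$ let $W'_j$ be spanned by the $w_i,w_i^*$ with $i>j$. Let $\mathcal J_j$ be defined like $\mathcal J$, but with the integration over $(N'\cap Sp(W_j'))\bs Sp(W'_j)$. By the estimates of Lemma \ref{support}, these integrals converge absolutely, and locally uniformly under translation of $\theta$ and $\varphi$. We have $\mathcal J_0=\mathcal J$ and $\mathcal J_m=\Lambda\otimes\ell_{\sigma'}\neq0$. So it suffices to show that $\mathcal J_{j-1}=0$ implies $\mathcal J_j=0$.

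For $z\in W'_{j-1}$ put $r(z)=\exp(x_j\cdot z)$. This element fixes all the $x_i$ and sends $y_i$ to $y_i+\la w_i,z\ra x_j$. It therefore lies in $U$, and it acts on $\Lambda$ by $\psi(\la w_j,z\ra)$. For $h\in Sp(W'_{j-1})$ we have $hr(z)h^{-1}=r(hz)$. Hence
$$\Lambda\bigl(h\,r(z)\theta\bigr)=\psi\bigl(\la h^{-1}w_j,z\ra\bigr)\Lambda(h\theta).$$
Integrate first over the stabilizer of $w_j$. We see that $z\mapsto\mathcal J_{j-1}(r(z)\theta,\varphi)$ is the Fourier transform of the function
$$h^{-1}w_j\mapsto\mathcal J_j(h\theta,h^\iota\varphi).$$
This function is continuous and integrable on the open orbit of $w_j$ in $W'_{j-1}$. If its Fourier transform vanishes then so does the function. Its value at $w_j$ is $\mathcal J_j(\theta,\varphi)$.
\end{proof}

\begin{proof}[Proof of Theorem D]
Put $c(d)=c_{\sigma'}(d)c_{\sigma''}(d)$ and choose $d_0\in\mathcal D$ with $c(d_0)\neq0$. Let $\mathcal V$ be the space of smooth vectors of $L^2_\phi$ which are spherical outside $S$. By (II) it is a finite multiplicity free sum of irreducible representations of $\Mp(W)(F_S)$. Define functionals on it by
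$$A_d(\Phi)=|t_d|_S^{(m+1)(m+2)/2}\,W_d(\Phi)\bigl(\mm_{m+1}(t_d)^{-1}\bigr).$$

By Lemma \ref{hecke}, the functions $\Phi_{\theta,\varphi}$ span an invariant subspace of $\mathcal V$. Its closure $\mathcal V_1$ is a sum of some of the irreducible summands. By Proposition \ref{formula}, $A_{d_0}$ is non-zero on $\mathcal V_1$, and $c(d_0)A_d=c(d)A_{d_0}$ on $\mathcal V_1$ for every $d\in\mathcal D$. Choose a summand $\sigma$ of $\mathcal V_1$ on which $A_{d_0}$ does not vanish. By \eqref{cdef},
$$c_\sigma(d)=\frac{c_\sigma(d_0)}{c(d_0)}\,c(d),\qquad c_\sigma(d_0)\neq0 .$$
This is the first assertion. The second is trivial if the product is identically zero, and otherwise follows by induction on $n$.
\end{proof}

\end{document}
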